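\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RN}{\mathbb{R}^N}
\newcommand{\Lc}{\mathscr{L}}
\newcommand{\Cc}{\mathcal{C}}
\numberwithin{equation}{section}

\title[Smoothness of the blow-up set]{Smoothness of the blow-up set through finite differences for the semilinear heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35B44, 35K58; Secondary: 35B65}
\keywords{Blow-up set, Regularity, Finite differences, Semilinear heat equation}

\begin{document}

\begin{abstract}
Let $u$ be a solution of $\partial_t u=\Delta u+|u|^{p-1}u$ in $\RN$, with $p>1$ and $(N-2)p<N+2$, which blows up in finite time on a set $S$. Ghoul, Nguyen and Zaag proved that if $S$ is an $(N-\ell)$-dimensional continuum near a point where the blow-up profile is nondegenerate in $\ell$ directions, then $S$ is a $\Cc^2$ manifold there. We give a short proof of this theorem, which shows that $S$ is in fact $\Cc^\infty$. The proof needs no refined asymptotic expansion. We take finite differences of the rescaled solution with respect to the blow-up point. These differences are bounded, and one linear estimate shows that they can only grow slowly, whereas a displacement of the point in a normal direction grows fast. Comparing the two rates bounds the difference quotients of $S$ of every order.
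\end{abstract}

\maketitle

\section{Introduction.}

This paper deals with the Cauchy problem
\begin{equation}\label{eq:u}
\left\{
\begin{array}{rcl}
\partial_t u&=&\Delta u+|u|^{p-1}u,\\
u(0)&=&u_0\in L^\infty(\RN),
\end{array}
\right.
\end{equation}
where $u$ is real-valued and may change sign, $p>1$ and $(N-2)p<N+2$. We set
$$\beta=\frac1{p-1},\qquad \kappa=\beta^\beta .$$
Suppose that the maximal existence time $T$ of $u$ is finite. The blow-up set $S$ consists of the points $a\in\RN$ such that $u$ is unbounded in every neighborhood of $(a,T)$.

The possible behaviors of $u$ near a point $\hat a\in S$ were classified in \cite{FK92,FL93,HV93,Vel92}. In the nondegenerate case, after changing $u$ into $-u$ if necessary, there are an orthogonal matrix $Q$ and an integer $\ell\in\{1,\dots,N\}$ such that
\begin{equation}\label{eq:profile}
(T-t)^\beta u\Big(\hat a+Q\xi\sqrt{(T-t)|\log(T-t)|},\,t\Big)\longrightarrow
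f_\ell(\xi)=\Big(p-1+\frac{(p-1)^2}{4p}\sum_{i=1}^\ell\xi_i^2\Big)^{-\beta}
\end{equation}
as $t\to T$, uniformly for $\xi$ in compact sets. If $\ell=N$, the point $\hat a$ is isolated in $S$ \cite{Vel92}. If $\ell\le N-1$, blow-up points may accumulate at $\hat a$ along the weak tangent plane
$$\pi_{\hat a}=\hat a+Q\big(\{0\}\times\R^{N-\ell}\big),$$
and one may ask how regular $S$ is.

Zaag \cite{Zaa02a} showed that if $S$ is an $(N-\ell)$-dimensional continuum near $\hat a$, then it is a $\Cc^1$ manifold. For $\ell=1$, he improved this to $\Cc^{1,\alpha}$ for all $\alpha<\frac12$ in \cite{Zaa02b}, and to $\Cc^2$ in \cite{Zaa06}. Ghoul, Nguyen and Zaag \cite{GNZ} then reached $\Cc^2$ for every $\ell$. Their proof starts from the stability of the profile along $S$, established in \cite{Zaa02a}. Following \cite{FZ00}, it classifies the differences of two solutions with the same profile. It then subtracts from $u$ a member of the $\frac{\ell(\ell+1)}2$-parameter family of solutions constructed in \cite{NZ17}, and expands the remainder. A geometric constraint on this expansion raises the regularity in three stages: $\Cc^{1,\frac12-\eta}$, $\Cc^{1,1-\eta}$ and $\Cc^2$. We know of no other proof, and of no result beyond $\Cc^2$ for \eqref{eq:u}.

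Our purpose is to give a direct proof which uses none of these steps. The main result is the following.

\begin{theorem}[Smoothness of the blow-up set assuming $\Cc^1$ regularity]\label{th:1}
Let $N\ge2$ and $1\le\ell\le N-1$. Let $u$ be a solution of \eqref{eq:u} with blow-up time $T<+\infty$, and let $\hat a\in S$ satisfy \eqref{eq:profile}. If $S$ is a $\Cc^1$ manifold of dimension $N-\ell$ near $\hat a$, then it is a $\Cc^\infty$ manifold near $\hat a$.
\end{theorem}

As in \cite{GNZ}, the $\Cc^1$ assumption can be replaced by a continuity assumption.

\begin{theorem}[Smoothness of the blow-up set assuming continuity]\label{th:2}
Let $N$, $\ell$, $u$ and $\hat a$ be as above. Let $\Gamma:(-1,1)^{N-\ell}\to S$ be continuous, with $\Gamma(0)=\hat a$. Assume that for every $\epsilon\in(0,1)$, the orthogonal projection of $\Gamma((-\epsilon,\epsilon)^{N-\ell})$ on $\pi_{\hat a}$ is a neighborhood of $\hat a$ in $\pi_{\hat a}$. Then, in some ball centered at $\hat a$, both $S$ and $\operatorname{Im}\Gamma$ coincide with the graph of a $\Cc^\infty$ map over an open cube of $\pi_{\hat a}$ centered at $\hat a$.
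\end{theorem}

\begin{remark}
With $\Cc^2$ in place of $\Cc^\infty$, these are Theorems 1.1 and 1.1' of \cite{GNZ}. The latter also assumes that $N-\ell$ independent $\Cc^1$ curves of $S$ start from each point of $\operatorname{Im}\Gamma$, which we do not need. The paper \cite{GNZ} contains in addition an expansion of $u$ around the solutions of \cite{NZ17}. We neither use nor reprove that expansion, but we recover the resulting curvature formula at $\hat a$ in Remark \ref{rem:curv}.
\end{remark}

Let us explain the idea. For $a\in\RN$, the function
\begin{equation}\label{eq:W}
W_a(y,s)=e^{-\beta s}\,u\big(a+e^{-s/2}y,\,T-e^{-s}\big)
\end{equation}
is a bounded solution of
\begin{equation}\label{eq:eqW}
\partial_sW=\Delta W-\tfrac12y\cdot\nabla W-\beta W+|W|^{p-1}W,
\end{equation}
an equation which does not involve $a$. The linearized operator at $W=\kappa$ is
$$\Lc=\Delta-\tfrac12y\cdot\nabla+1,$$
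with eigenvalues $1,\frac12,0,-\frac12,\dots$ Take two blow-up points $a,b$ near $\hat a$. The difference $W_b-W_a$ is bounded, so the positive modes cannot dominate it. Relative to its initial size $O(|b-a|)$, it therefore grows at most like $e^{\mu s}$, for any $\mu>0$. On the other hand, at a fixed time it is close to $e^{s/2}(b-a)\cdot\nabla W_{\hat a}$, and \eqref{eq:profile} forces this function to grow at least like $e^{3s/8}$ when $b-a$ is normal to $\pi_{\hat a}$. Hence the normal part of $b-a$ is controlled by its tangential part, and $S$ is a Lipschitz graph.

The same argument applies to a difference of order $k$ with tangential step $h$. The only new terms are products of differences of lower order, which are $O(|h|^ke^{\mu s})$ by induction. So the $k$-th differences of the graph are $O(|h|^k)$. The orders $k\le3$ already give $\Cc^2$.

The tools are classical. Growth at an arbitrarily small exponential rate is the mechanism behind the smoothness of center manifolds \cite{VvG87}. We combine it with Nirenberg's method of difference quotients, so that no invariant manifold has to be built. The center manifold viewpoint on \eqref{eq:eqW} and the weighted estimates for $\Lc$ go back to Filippas and Kohn \cite{FK92} and to Herrero and Vel\'azquez \cite{HV93}. Differences of two solutions were studied by Fermanian Kammerer and Zaag \cite{FZ00}. Changing the base point in \eqref{eq:W} in order to constrain $S$ is an idea of \cite{Zaa02b,Zaa06}, and Merle and Zaag \cite{MZ21} combine it with the boundedness of $W_b$ near degenerate points. Related regularity results for singular sets have been obtained by other methods for mean curvature flow \cite{SWX25,FHW26} and for minimal submanifolds \cite{HS26}.

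Section \ref{sec:2} contains the proof of the theorems, except for two auxiliary propositions, which are proved in Section \ref{sec:3}.

\section{Setting of the problem and proof of the smoothness of the blow-up set.}\label{sec:2}

From now on we assume \eqref{eq:profile} with $1\le \ell\le N-1$. After a rigid motion, $\hat a=0$ and $Q=\mathrm{Id}$. No assumption on $S$ is made until the end of Part 3. We write
$$x=(\bar x,\tilde x)\in\R^\ell\times\R^{N-\ell},\qquad B_r=B(0,r),\qquad S_r=S\cap B_r,$$
and we denote by $\|\cdot\|_q$ the norm of $L^q_\rho=L^q(\rho\,dy)$, where $\rho(y)=(4\pi)^{-N/2}e^{-|y|^2/4}$.

Apart from the maximum principle, interior parabolic estimates and the Hermite expansion in $L^2_\rho$, we use three published results. None of them concerns the blow-up set.
\begin{itemize}
\item[(A)] \emph{Blow-up rate} (Giga and Kohn \cite{GK87}; Giga, Matsui and Sasayama \cite{GMS04}). There is $C>0$ such that $\|u(t)\|_{L^\infty}\le C(T-t)^{-\beta}$ for $0\le t<T$.
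\item[(B)] \emph{Liouville theorem} (Merle and Zaag \cite{MZ00}). For $p>1$ and $(N-2)p<N+2$, a solution of $\partial_tv=\Delta v+|v|^{p-1}v$ on $\RN\times(-\infty,0)$ such that $|v(x,t)|\le C|t|^{-\beta}$ does not depend on $x$.
\item[(C)] \emph{Hypercontractivity} (Nelson \cite{Nel73}). The Ornstein--Uhlenbeck semigroup $P_\sigma=e^{\sigma(\Lc-1)}$ is positive and is a contraction of each $L^q_\rho$. If $2\le q<\infty$ and $\sigma\ge\log(q-1)$, then $\|P_\sigma\phi\|_q\le\|\phi\|_2$.
\end{itemize}

The proof has three parts. Part 1 localizes the solution, Part 2 gives the two growth rates, and Part 3 compares them.

\subsection{Part 1: Localization near the blow-up point.}

The nonlinearity need not be smooth at $u=0$. We therefore modify $u$ away from the origin so as to make it positive, at the price of a harmless source term.

\begin{proposition}[Uniform bounds along the blow-up set]\label{pr:loc}
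There exist $r>0$, $s_0\ge1$ and a smooth positive function $U$ on $\RN\times[T-e^{-s_0},T)$, equal to $u$ for $|x|<2r$, such that the functions
\begin{equation}\label{eq:w}
w_a(y,s)=e^{-\beta s}\,U\big(a+e^{-s/2}y,\,T-e^{-s}\big),\qquad y\in\RN,\ s\ge s_0,
\end{equation}
have the following properties.

$(i)$ There are $c_0,C_0>0$ and a function $\epsilon(s)$ tending to $0$ as $s\to+\infty$ such that, for all $a\in S_r$,
\begin{equation}\label{eq:bounds}
c_0(1+|y|)^{-2\beta}\le w_a(y,s)\le C_0,\qquad |w_a(y,s)-\kappa|\le\epsilon(s)(1+|y|).
\end{equation}

$(ii)$ Each derivative $\nabla^jw_a(y,s)$ is bounded uniformly in $(a,y)$ on bounded intervals of $s$. For all $a\in B_r$,
\begin{equation}\label{eq:eqw}
\partial_sw_a=\Lc w_a+\Phi(w_a)+E_a,\qquad \Phi(w)=w^p-p\beta w,
\end{equation}
where, for every $j\ge0$ and some constant $M_j$ independent of $(a,y,s)$,
\begin{equation}\label{eq:E}
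|\nabla_a^jE_a(y,s)|\le M_j(1+|y|)^{M_j}.
\end{equation}
\end{proposition}

\begin{proof}
This follows from (A), (B) and the maximum principle; see Section \ref{sec:loc}. Note that no rate is required for $\epsilon(s)$.
\end{proof}

Since $\Phi'(\kappa)=0$, we have $|\Phi'(z)|\le C|z-\kappa|$ for $0<z\le C_0$. By \eqref{eq:bounds}, there is thus a constant $C_1$ such that every convex combination $Z$ of values $w_a(y,s)$ with $a\in S_r$ satisfies
\begin{equation}\label{eq:Phi}
|\Phi'(Z)|\le C_1\min\{1,\epsilon(s)(1+|y|)\},\qquad
|\Phi^{(m)}(Z)|\le C(m)(1+|y|)^{2\beta m}\quad(m\ge2).
\end{equation}

\subsection{Part 2: Slow growth of bounded solutions and fast growth of normal translations.}

The following linear estimate expresses the absence of eigenvalues of $\Lc$ in $(0,\frac12)$.

\begin{proposition}[Bounded solutions grow slowly]\label{pr:lin}
Let $0<\mu<\frac12$ and $2\le q<\infty$. There is a constant $K(\mu,q)$, depending otherwise only on $N$, $s_0$, $C_1$ and the function $\epsilon$, with the following property. Let $g$ be a bounded classical solution of
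\begin{equation}\label{eq:lin}
\partial_sg=\Lc g+\alpha g+F\quad\text{on }\RN\times[s_0,+\infty),\qquad
|\alpha|\le C_1\min\{1,\epsilon(s)(1+|y|)\},
\end{equation}
where $\alpha$ and $F$ are continuous, and $\nabla g$, $\nabla^2g$ and $F$ grow at most polynomially in $y$, locally uniformly in $s$. Then, for all $s\ge s_0$,
$$\|g(s)\|_q\le K(\mu,q)\,e^{\mu s}\Big(\|g(s_0)\|_q+\sup_{\tau\ge s_0}e^{-\mu\tau/2}\|F(\tau)\|_q\Big).$$
\end{proposition}

\begin{proof}
This is an energy estimate; see Section \ref{sec:lin}. The point is that $K(\mu,q)$ does not depend on $\sup|g|$.
\end{proof}

The next lemma is the only place where the shape of the profile $f_\ell$ matters.

\begin{lemma}[Normal translations grow fast]\label{le:normal}
There is $c>0$ such that, for all large $s$ and all $v\in\R^\ell\times\{0\}$,
$$\|v\cdot\nabla w_0(s)\|_2\ge c\,e^{-s/8}|v|.$$
\end{lemma}

\begin{proof}
We may assume that $|v|=1$. Set
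$$I_v(\phi)=\int_{B_1}(v\cdot\xi)\,(v\cdot\nabla\phi)\,d\xi=\int_{\partial B_1}(v\cdot\xi)^2\phi-\int_{B_1}\phi .$$
By \eqref{eq:profile}, $\phi_s(\xi)=w_0(\sqrt s\,\xi,s)$ converges to $f_\ell$ uniformly on $\overline{B_1}$. Hence $I_v(\phi_s)\to I_v(f_\ell)$, uniformly in $v$. The limit is negative and independent of $v$, because $f_\ell$ is a strictly decreasing function of $|\bar\xi|$. For large $s$ we obtain
$$c\le\|v\cdot\nabla\phi_s\|_{L^2(B_1)}=s^{\frac12-\frac N4}\|v\cdot\nabla w_0(s)\|_{L^2(B_{\sqrt s})}\le Ce^{s/8}\|v\cdot\nabla w_0(s)\|_2,$$
since $N\ge2$ and $\rho\ge(4\pi)^{-N/2}e^{-s/4}$ on $B_{\sqrt s}$.
\end{proof}

\subsection{Part 3: Finite differences along the blow-up set and conclusion of Theorems \ref{th:1} and \ref{th:2}.}

For a finite sequence $(z_i)$, we write $Dz_i=z_{i+1}-z_i$. Expressions such as $D^j\Psi(z_i)$ and $D^jw_{a_i}$ denote the $j$-th differences of the sequences $(\Psi(z_i))$ and $(w_{a_i})$.

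\begin{lemma}[Discrete chain rule]\label{le:chain}
Let $k\ge1$, let $z_0,\dots,z_k\in\R^n$, and set
$$Z(\theta)=(1+\theta_1D)\cdots(1+\theta_kD)z_0,\qquad\theta\in[0,1]^k.$$
Then $Z(\theta)$ lies in the convex hull $H$ of the $z_i$. For every function $\Psi$ which is smooth near $H$,
$$\Big|D^k\Psi(z_0)-\int_{[0,1]^k}\nabla\Psi(Z(\theta))\,d\theta\cdot D^kz_0\Big|
\le C(k,n)\max_{2\le m\le k}\sup_H|\nabla^m\Psi|\ \sum_{j=1}^{k-1}\sum_{i=0}^{k-j}|D^jz_i|^{k/j},$$
where the right-hand side is $0$ if $k=1$.
\end{lemma}

\begin{proof}
Each factor $1+\theta_\nu D$ is a convex combination of the identity and the shift. Thus $Z(\theta)\in H$, and the derivative of $Z$ with respect to $j$ distinct variables is a convex combination of the $D^jz_i$, $0\le i\le k-j$. Moreover, $Z=z_i$ at each vertex of the cube with $i$ coordinates equal to $1$. Therefore
$$D^k\Psi(z_0)=\int_{[0,1]^k}\partial_{\theta_1}\cdots\partial_{\theta_k}(\Psi\circ Z)\,d\theta
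=\sum\int_{[0,1]^k}\nabla^m\Psi(Z)\big(\partial_{I_1}Z,\dots,\partial_{I_m}Z\big)\,d\theta,$$
where the sum runs over the partitions $\{I_1,\dots,I_m\}$ of $\{1,\dots,k\}$. The partition with one block gives the main term. In the other terms $|I_\nu|<k$, and $\prod_\nu|\partial_{I_\nu}Z|\le\max_\nu|\partial_{I_\nu}Z|^{k/|I_\nu|}$ because $\sum_\nu|I_\nu|=k$.
\end{proof}

We now fix the neighborhood of the origin in which we work. Put
$$L_q=e^{s_0/2}\|\nabla w_0(s_0)\|_{L^\infty}+M_1\big\|(1+|y|)^{M_1}\big\|_q,\qquad K_*=K(\tfrac14,2)\,L_2 .$$
By Lemma \ref{le:normal}, we can choose $s_1\ge s_0$ such that
\begin{equation}\label{eq:s1}
e^{s_1/4}\|v\cdot\nabla w_0(s_1)\|_2\ge(K_*+2)|v|\qquad\text{for all }v\in\R^\ell\times\{0\}.
\end{equation}
Since $w_a(y,s)=w_0(y+e^{s/2}a,s)$ and $\nabla^2w_0(s_1)$ is bounded, we can then choose $\delta\in(0,r)$ such that
\begin{equation}\label{eq:delta}
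e^{s_1/4}\|\nabla w_a(s_1)-\nabla w_0(s_1)\|_{L^\infty}\le1\qquad\text{for all }a\in B_\delta.
\end{equation}

\begin{proposition}[Differences of all orders]\label{pr:key}
Let $k\ge1$, $0<\mu<\frac12$ and $2\le q<\infty$. There is a constant $C$ such that, whenever $a_0,\dots,a_k\in S_\delta$ and $h\in\R^{N-\ell}$ satisfy $\tilde a_i=\tilde a_0+ih$ for all $i$,
\begin{equation}\label{eq:key}
|D^ka_0|\le C|h|^k\qquad\text{and}\qquad\|D^kw_{a_0}(s)\|_q\le C|h|^ke^{\mu s}\quad\text{for all }s\ge s_0.
\end{equation}
\end{proposition}

\begin{proof}
We argue by induction on $k$. Assume the statement for all orders $j<k$ and all $\mu$ and $q$; for $k=1$ nothing is assumed. This hypothesis applies to each string $a_i,\dots,a_{i+j}$. Set
$$v=D^ka_0,\qquad g=D^kw_{a_0}.$$
We have $\tilde v=h$ if $k=1$ and $\tilde v=0$ otherwise, so $|\tilde v|\le|h|^k$ in both cases. Below, $C$ may depend on $k$, $\mu$ and $q$, but not on $h$ or on the points $a_i$.

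\medskip
\noindent\emph{Step 1: $g$ at a fixed time.} Apply Lemma \ref{le:chain} to the map $a\mapsto w_a(y,s)$, whose gradient is $e^{s/2}\nabla w_a(y,s)$. Since $|D^ja_i|^{k/j}\le C|h|^k$ for $j<k$, we get
\begin{equation}\label{eq:fixed}
\Big\|g(s)-e^{s/2}\int_{[0,1]^k}v\cdot\nabla w_{A(\theta)}(s)\,d\theta\Big\|_{L^\infty}\le C|h|^k\qquad\text{for }s\in\{s_0,s_1\},
\end{equation}
where $A(\theta)\in B_\delta$ is a convex combination of the $a_i$.

\medskip
\noindent\emph{Step 2: $g$ grows slowly.} The function $g$ is bounded. By \eqref{eq:eqw}, it solves $\partial_sg=\Lc g+\alpha g+F$ with
$$\alpha=\int_{[0,1]^k}\Phi'(Z(\theta))\,d\theta,\qquad F=R+D^kE_{a_0},\qquad R=D^k\Phi(w_{a_0})-\alpha g,$$
where $Z(\theta)$ is built from the numbers $z_i=w_{a_i}(y,s)$. By \eqref{eq:Phi}, $\alpha$ satisfies the bound in \eqref{eq:lin}. Lemma \ref{le:chain}, together with \eqref{eq:Phi} and \eqref{eq:E}, gives
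\begin{align*}
|R|&\le C(1+|y|)^{2\beta k}\sum_{j=1}^{k-1}\sum_{i=0}^{k-j}|D^jw_{a_i}|^{k/j},\\
|D^kE_{a_0}|&\le M_1(1+|y|)^{M_1}|v|+C(1+|y|)^C|h|^k.
\end{align*}
By the Cauchy--Schwarz inequality and the induction hypothesis, used with the rate $\frac\mu{2k}$ and the exponents $\frac{2qk}j$,
$$\|R(s)\|_q\le C\sum_{j=1}^{k-1}\sum_{i=0}^{k-j}\|D^jw_{a_i}(s)\|_{2qk/j}^{k/j}\le C|h|^ke^{\mu s/2}.$$
Adding \eqref{eq:fixed} at $s=s_0$, we find that
$$\|g(s_0)\|_q+\sup_{\tau\ge s_0}e^{-\mu\tau/2}\|F(\tau)\|_q\le L_q|v|+C|h|^k.$$
Proposition \ref{pr:lin} now yields
\begin{equation}\label{eq:slow}
e^{-\mu s}\|g(s)\|_q\le K(\mu,q)L_q|v|+C|h|^k\qquad\text{for all }s\ge s_0.
\end{equation}
This holds for every $\mu\in(0,\frac12)$ and every $q\in[2,\infty)$.

\medskip
\noindent\emph{Step 3: Comparison at time $s_1$.} We use \eqref{eq:fixed} and \eqref{eq:delta}, and then \eqref{eq:s1} for the vector $(\bar v,0)$, recalling that $|\tilde v|\le|h|^k$:
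$$e^{-s_1/4}\|g(s_1)\|_2\ge e^{s_1/4}\|v\cdot\nabla w_0(s_1)\|_2-|v|-C|h|^k\ge(K_*+1)|v|-C|h|^k.$$
By \eqref{eq:slow} with $\mu=\frac14$ and $q=2$, the left-hand side is at most $K_*|v|+C|h|^k$. Hence $|v|\le C|h|^k$, which is the first estimate in \eqref{eq:key}. Inserting it in \eqref{eq:slow} gives the second.
\end{proof}

Both theorems follow from the next statement, which requires no hypothesis on $S$.

\begin{proposition}[Local structure of the blow-up set]\label{pr:graph}
Let $\Omega=\{\tilde a:\ a\in S_\delta\}$. There is a Lipschitz map $\gamma:\Omega\to\R^\ell$ such that $S_\delta=\{(\gamma(\xi),\xi):\ \xi\in\Omega\}$. This map is $\Cc^\infty$ in the interior of $\Omega$.
\end{proposition}

\begin{proof}
For $k=1$, Proposition \ref{pr:key} states that $|b-a|\le C|\tilde b-\tilde a|$ for all $a,b\in S_\delta$. This is the first assertion. For any $k\ge1$, any unit vector $e\in\R^{N-\ell}$ and $\lambda>0$, it gives
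$$\Big|\lambda^{-k}\sum_{i=0}^k(-1)^{k-i}\binom ki\gamma(\xi+i\lambda e)\Big|\le C(k)$$
as long as the points $\xi+i\lambda e$ belong to $\Omega$. As $\lambda\to0$, these quotients converge to $(e\cdot\nabla)^k\gamma$ in the sense of distributions in the interior of $\Omega$. So $(e\cdot\nabla)^k\gamma$ is bounded there. By polarization, every derivative of order $k$ is a linear combination of such directional derivatives. Thus $\gamma\in W^{k,\infty}$ in the interior of $\Omega$ for all $k$, and $\gamma$ is smooth there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:1}]
The inequality $|a|\le C|\tilde a|$ on $S_\delta$ shows that the projection $a\mapsto\tilde a$ is injective on the tangent space of $S$ at $0$, which has dimension $N-\ell$. By the inverse function theorem, $0$ is interior to $\Omega$, and Proposition \ref{pr:graph} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:2}]
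Choose $\epsilon$ so small that $\Sigma=\Gamma((-\epsilon,\epsilon)^{N-\ell})$ is contained in $S_\delta$. The projection of $\Sigma$ contains a cube $I=(-\delta_1,\delta_1)^{N-\ell}$. By Proposition \ref{pr:graph}, $\gamma$ is smooth on $I$, and its graph over $I$ lies in $\Sigma$. With $\delta'=\min\{\delta,\delta_1\}$ we get
$$S\cap B_{\delta'}\subset\operatorname{graph}(\gamma|_I)\subset\operatorname{Im}\Gamma\subset S,$$
so these sets coincide in $B_{\delta'}$.
\end{proof}

\begin{remark}[Curvature of the blow-up set]\label{rem:curv}
In the setting of Theorem \ref{th:1}, it is known that $\nabla\gamma(0)=0$ and that $W_0=\kappa+\frac\kappa{2ps}\big(\ell-\frac{|\bar y|^2}2\big)+o(\frac1s)$ in $L^2_\rho$ (see \cite{Vel92,Zaa02a}). Let $i\le\ell<j,n$. By \eqref{eq:key} with $k=2$, the second derivatives of $\xi\mapsto\int w_{(\gamma(\xi),\xi)}\,y_i\,\rho\,dy$ are $O(e^{s/4})$. At $\xi=0$ this reads
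$$e^s\int\partial^2_{jn}w_0\;y_i\,\rho\,dy+e^{s/2}\sum_{m=1}^\ell\partial^2_{jn}\gamma_m(0)\int\partial_mw_0\;y_i\,\rho\,dy=O(e^{s/4}).$$
We integrate by parts and recall that $w_0=W_0$ for $|y|\le re^{s/2}$. The last integral equals $-\frac\kappa{ps}\delta_{im}+o(\frac1s)$, and we recover the formula of \cite[Theorem 1.3]{GNZ} at $\hat a$:
$$\partial^2_{jn}\gamma_i(0)=\frac p{4\kappa}\lim_{s\to+\infty}se^{s/2}\int W_0(y,s)\,y_i\,(y_jy_n-2\delta_{jn})\,\rho\,dy .$$
\end{remark}

\section{Proof of Propositions \ref{pr:loc} and \ref{pr:lin}.}\label{sec:3}

\subsection{Uniform bounds along the blow-up set.}\label{sec:loc}

We prove Proposition \ref{pr:loc}. Steps 1--3 are essentially known: see \cite{GK89} for the convergence to $\kappa$, and \cite{MZ00} for the ODE behavior and the constant sign near a blow-up point. We include the arguments so that only (A) and (B) are needed.

\medskip
\noindent\emph{Step 1: ODE behavior.} The quantity $\omega(s)=\|\nabla W_a(s)\|_{L^\infty}+\|\Delta W_a(s)\|_{L^\infty}$ does not depend on $a$. We claim that it tends to $0$. Take any $x_n\in\RN$ and $\lambda_n\to0^+$. By (A), the solutions $\lambda_n^{2\beta}u(x_n+\lambda_nx,T+\lambda_n^2t)$ are bounded by $C|t|^{-\beta}$. By interior estimates, a subsequence converges in $\Cc^{2,1}_{loc}(\RN\times(-\infty,0))$, and by (B) the limit does not depend on $x$. Evaluating the gradient and the Laplacian at $(0,-1)$ proves the claim.

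By \eqref{eq:eqW}, the bounded function $z(x,s)=W_x(0,s)$ satisfies
$$\big|\partial_sz-\big(|z|^{p-1}z-\beta z\big)\big|\le\omega(s).$$
Fix $\eta\in(0,\kappa)$. There is $\sigma_\eta$ such that, for $s\ge\sigma_\eta$, the derivative $\partial_sz$ is negative wherever $z=\kappa-\eta$, and exceeds a positive constant wherever $z\ge\kappa+\eta$. Since $z$ is bounded, the second property gives
\begin{equation}\label{eq:zup}
z(x,s)\le\kappa+\eta\qquad\text{for all }x\in\RN,\ s\ge\sigma_\eta.
\end{equation}

\medskip
\noindent\emph{Step 2: Uniform convergence to $\kappa$.} We first show that
\begin{equation}\label{eq:crit}
\text{if $z(b,s')<\kappa-\eta$ for some $s'\ge\sigma_\eta$, then $u$ is bounded from above near $(b,T)$.}
\end{equation}
The inequality $z(\cdot,s')<\kappa-\eta$ holds on a closed ball $\overline B(b,d)$, and by Step 1 it persists there for $s\ge s'$. In other words, $u\le(\kappa-\eta)(T-t)^{-\beta}$ on $\overline B(b,d)\times[T-e^{-s'},T)$. On this cylinder we use a barrier in the style of \cite{FM85}:
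$$V=m\,(T-t+\psi)^{-\beta},\qquad m=\kappa-\frac\eta2,\qquad\psi(x)=\vartheta\big(d^2-|x-b|^2\big)^2 .$$
For small $\vartheta>0$ we have $u\le V$ on the parabolic boundary. Moreover,
$$\partial_tV-\Delta V-V^p=\frac m{(T-t+\psi)^{\beta+1}}\Big[\beta-m^{p-1}+\beta\Delta\psi-\beta(\beta+1)\frac{|\nabla\psi|^2}{T-t+\psi}\Big].$$
This is positive for small $\vartheta$, because $m^{p-1}<\beta$, $|\Delta\psi|\le C\vartheta$ and $|\nabla\psi|^2\le C\vartheta\psi$. Hence $u\le V$, and \eqref{eq:crit} follows.

By \eqref{eq:profile}, $z(0,s)\to\kappa$. We can therefore apply \eqref{eq:crit} to the solution $-u$ with $b=0$. This gives $M,r_0>0$ such that
\begin{equation}\label{eq:below}
u\ge-M\qquad\text{on }B_{r_0}\times[T-r_0^2,T).
\end{equation}
If $a\in S_{r_0}$, then $u$ must be unbounded from above near $(a,T)$. By \eqref{eq:crit} and \eqref{eq:zup}, we get $|z(a,s)-\kappa|\le\eta$ for all $s\ge\sigma_\eta$. Since $\eta$ is arbitrary and $\omega(s)\to0$,
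\begin{equation}\label{eq:unif}
\sup_{a\in S_{r_0},\ y\in\RN}\frac{|W_a(y,s)-\kappa|}{1+|y|}\longrightarrow0\qquad\text{as }s\to+\infty.
\end{equation}

\medskip
\noindent\emph{Step 3: A lower bound.} Let $a\in S_{r_0/2}$, and let $(x,t)$ be such that $\lambda=(T-t+|x-a|^2)^{1/2}$ is small. By \eqref{eq:unif}, $u(\cdot,T-\lambda^2)\ge\frac\kappa2\lambda^{-2\beta}$ on $B(a,2\lambda)$. By \eqref{eq:below}, the function $u(\cdot,\tau)+M+M^p\tau$ is a nonnegative supersolution of the heat equation on $B(a,2\lambda)$ for $T-\lambda^2\le\tau<T$. Let $\varphi>0$ be the first Dirichlet eigenfunction of $-\Delta$ on $B_2$, with maximum $1$ and eigenvalue $\nu_1$. The maximum principle, applied over a time interval of length at most $\lambda^2$, gives
$$u(x,t)+M+M^pT\ge\frac\kappa2\lambda^{-2\beta}e^{-\nu_1}\varphi\Big(\frac{x-a}\lambda\Big).$$
Since $|x-a|\le\lambda$, there are $c>0$ and $\lambda_0\in(0,\min\{1,r_0/4\})$, independent of $a$, such that
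\begin{equation}\label{eq:lower}
u(x,t)\ge c\,\big(T-t+|x-a|^2\big)^{-\beta}\ge1\qquad\text{whenever }T-t+|x-a|^2\le\lambda_0^2.
\end{equation}

\medskip
\noindent\emph{Step 4: Truncation.} Let $r=\lambda_0/6$ and $s_0=-2\log r$. Then \eqref{eq:lower} holds on $B_{4r}\times[T-2r^2,T)$ for every $a\in S_r$. In particular $u\ge1$ on this cylinder, so $u$ is smooth there.

On $B_{3r}\times[T-r^2,T)$, each $\nabla^ju$ is bounded by a constant times a power of $(T-t)^{-1}$. Indeed, for $j=0$ this is (A). If such bounds hold up to order $j$ on an intermediate cylinder, then $(\partial_t-\Delta)\nabla^ju=\nabla^j(u^p)$ obeys one too, because $u\ge1$. The interior gradient estimate for the heat equation then gives the bound of order $j+1$ on any slightly smaller cylinder.

Take $\chi\in\Cc_c^\infty(B_{3r})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{2r}$, and set
$$U=1+\chi(u-1)\ge1 .$$
The function
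$$\mathcal E=\partial_tU-\Delta U-U^p=\chi u^p-U^p-2\nabla\chi\cdot\nabla u-(u-1)\Delta\chi$$
vanishes on $B_{2r}$, and all the space derivatives of $U$ and $\mathcal E$ are bounded on $\RN$ by constants times powers of $(T-t)^{-1}$. Since $p\beta=\beta+1$, equation \eqref{eq:eqw} holds with
$$E_a(y,s)=e^{-p\beta s}\,\mathcal E\big(a+e^{-s/2}y,\,T-e^{-s}\big).$$
The bound $w_a\le C_0$ comes from (A). We check the remaining estimates in two regions.

If $|y|\le re^{s/2}$, then $w_a=W_a$ and $E_a=0$ for all $a\in B_r$. In this region \eqref{eq:E} is trivial, and \eqref{eq:bounds} follows from \eqref{eq:lower} and \eqref{eq:unif}.

If $|y|>re^{s/2}$, then $e^s<|y|^2/r^2$. Hence $w_a\ge e^{-\beta s}\ge(r/|y|)^{2\beta}$ and $|w_a-\kappa|\le C\le Cr^{-1}e^{-s/2}|y|$. Finally, $|\nabla_a^jE_a|$ is bounded by a constant times a power of $e^s$, and so by a constant times a power of $|y|$. This proves Proposition \ref{pr:loc}.\hfill$\square$

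\subsection{Slow growth of bounded solutions.}\label{sec:lin}

We prove Proposition \ref{pr:lin}. Set
$$X=\|g(s_0)\|_q+\sup_{\tau\ge s_0}e^{-\mu\tau/2}\|F(\tau)\|_q,$$
which we may assume finite. All the constants below depend only on $\mu$, $q$, $N$, $s_0$, $C_1$ and the function $\epsilon$. Since $|\alpha|\le C_1$, the maximum principle gives
\begin{equation}\label{eq:duh}
|g(s)|\le e^{(1+C_1)\sigma}\Big(P_\sigma|g(s-\sigma)|+\int_0^\sigma P_\tau|F(s-\tau)|\,d\tau\Big),\qquad0\le\sigma\le s-s_0.
\end{equation}
Taking $\sigma=s-s_0$, we obtain, for any $s'\ge s_0$,
\begin{equation}\label{eq:short}
\|g(s)\|_2\le\|g(s)\|_q\le C(s')X\qquad\text{for }s_0\le s\le s'.
\end{equation}

\medskip
\noindent\emph{Step 1: An integral bound in $L^2_\rho$.} The function $G=e^{-\mu s}g$ solves
$$\partial_sG=(\Lc-\mu)G+\alpha G+e^{-\mu s}F.$$
Let $G=\sum_{n\ge0}G_n$ be its Hermite expansion, so that $\Lc G_n=(1-\frac n2)G_n$ and $\|\nabla G\|_2^2=\sum\frac n2\|G_n\|_2^2$. The formula
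$$JG=G_0+G_1-\sum_{n\ge2}G_n$$
defines a self-adjoint isometry of $L^2_\rho$. As $0<\mu<\frac12$, there is $c>0$ such that
$$\langle(\Lc-\mu)G,JG\rangle=\sum_{n\ge0}\Big|1-\frac n2-\mu\Big|\,\|G_n\|_2^2\ge3c\,\big(\|G\|_2^2+\|\nabla G\|_2^2\big).$$
Expanding $\|\nabla G-\frac y4G\|_2^2\ge0$ and integrating by parts gives $\||y|G\|_2^2\le16\|\nabla G\|_2^2+4N\|G\|_2^2$. Therefore
$$|\langle\alpha G,JG\rangle|\le C\epsilon(s)\big(\|G\|_2^2+\|\nabla G\|_2^2\big).$$
Choose $s_*\ge s_0$ such that $C\epsilon(s)\le c$ for $s\ge s_*$. For these $s$,
$$\frac12\frac d{ds}\langle G,JG\rangle\ge2c\|G\|_2^2-Xe^{-\mu s/2}\|G\|_2\ge c\|G\|_2^2-CX^2e^{-\mu s}.$$
Since $g$ is bounded, $\langle G,JG\rangle\to0$ as $s\to+\infty$. Integrating from $s_*$ to $+\infty$ and using \eqref{eq:short}, we get
\begin{equation}\label{eq:int}
\int_{s_*}^{+\infty}\|G(s)\|_2^2\,ds\le C\|G(s_*)\|_2^2+CX^2\le CX^2.
\end{equation}

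\medskip
\noindent\emph{Step 2: The bound in $L^q_\rho$.} Let $\sigma_0=\log(q-1)$. For $s\le s_*+\sigma_0+1$, the required estimate follows from \eqref{eq:short}. For larger $s$, \eqref{eq:int} provides $\sigma\in[\sigma_0,\sigma_0+1]$ such that $\|G(s-\sigma)\|_2\le CX$. Then \eqref{eq:duh} and (C) give
$$\|g(s)\|_q\le C\|g(s-\sigma)\|_2+CXe^{\mu s/2}\le CXe^{\mu s}.$$
This proves Proposition \ref{pr:lin}.\hfill$\square$

\end{document}
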